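\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\A{{\mathcal A}}
\def\CC{{\mathcal C}}
\def\U{{\mathcal U}}
\def\HH{{\mathcal H}}
\def\ff{{\mathbf f}}
\def\xx{{\mathbf x}}
\def\yy{{\mathbf y}}
\def\eps{\varepsilon}
\def\CAR{{\rm\underline{CAR}:\ }}
\def\CCR{{\rm\underline{CCR}:\ }}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Rp}{Re}

\title{\bf ENTROPY OF BOGOLIUBOV ACTIONS OF AMENABLE GROUPS, AND PURE STATES
WITH POSITIVE MEAN ENTROPY}
\author{Claude}
\date{Autonomous unpublished manuscript}

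\begin{document}
\maketitle

\begin{abstract}
We find the dynamical entropy of Bogoliubov actions of all countably infinite
amenable groups on CAR and CCR algebras, with respect to all invariant
quasi-free states, gauge-invariant or not. The same number bounds the entropy
of every invariant state with the same two-point function, and when it is
finite we describe the states that attain it. For lattice fermions this gives
the uniqueness of the entropy maximizer suggested by Lanford and Robinson, with
no regularity assumption. We also show that the equality of dynamical and mean
entropy does not extend to all invariant states: a translation-invariant pure
state can have any mean entropy below the maximal one. This disproves the
zero-entropy-density conjecture.
\end{abstract}

\section{Introduction and formulation of main results}\label{s1}

St{\o}rmer and Voiculescu \cite{SV} discovered that the
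Connes--Narnhofer--Thirring entropy \cite{CNT} of a Bogoliubov automorphism is
given by an integral over the absolutely continuous spectrum of the underlying
unitary. After further cases had been treated, in particular by Park and Shin
\cite{PS}, Neshveyev \cite{N} proved the formula for a single automorphism of
the CAR or the CCR algebra and every gauge-invariant quasi-free state defined
by a bounded operator. Actions of free abelian and of torsion-free abelian
groups were studied in \cite{BG} and \cite{GN}, and it is noted in \cite{N}
that the result extends to these groups.

Those proofs cut the representation into spectral pieces and move the pieces
along the dual group. We use no Fourier analysis. Instead, quasi-tilings
produce large orthonormal systems close to the orbits of finitely many vectors,
and we measure the corresponding occupation numbers in the commutant. This
works for every amenable group. The transformations need not be complex linear,
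the state need not be gauge-invariant, and no boundedness is needed for CCR.

Let $G$ be a countably infinite amenable group and $U$ an orthogonal
representation of $G$ on a separable real Hilbert space $K$. Let $T$ be an
operator commuting with $U$ such that $T^*=-T$ and $\|T\|\le1$. The CAR-algebra
$\A(K)$ is generated by selfadjoint elements $\Phi(f)$, linear in $f\in K$,
with $\Phi(f)^2=\|f\|^2$. The CCR-algebra $\U(K)$ is the universal
C$^*$-algebra generated by unitaries $W(f)$ with
$W(f)W(u)=e^{-i(Tf,u)}W(f+u)$; in a regular representation we write
$W(f)=e^{i\Phi(f)}$. The symbol $\CC(K)$ stands for either algebra, and
$\alpha$ for the action of $G$ induced by $U$. A state $\phi$ has
{\it covariance} $T$ if
\[
\phi(\Phi(f)\Phi(u))=(f,u)+i(Tf,u),\qquad f,u\in K.
\]
For CCR this means that $\phi$ is regular and each $\Phi(f)$ has second moment
$\|f\|^2$. Let $\omega_T$ be the centered quasi-free state with covariance $T$.
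All invariant quasi-free states reduce to this form (see Section~\ref{s2}).

Write $K=K_a\oplus K_s$, where $K_a$ is the largest invariant subspace that
embeds in a multiple of the regular representation. For a closed invariant
subspace $M$, let $\dim_GM\in[0,\infty]$ be the von Neumann dimension of
$M\cap K_a$, normalized by $\dim_G\ell^2(G;\R)=1$. Define a measure on $[0,1]$
by $\nu(I)=\dim_G1_I(|T|)K$, and put $\Tr_G\varphi(|T|)=\int\varphi\,d\nu$ for
Borel functions $\varphi\colon[0,1]\to[0,\infty]$, with $0\cdot\infty=0$.

\begin{theorem}\label{t1}
For all $G$, $U$ and $T$ as above,

\smallskip
\CAR $\displaystyle h_{\omega_T}(\alpha)=\frac12\Tr_G\bigl(\eta(A)+\eta(1-A)\bigr)$,
\quad where $\displaystyle A=\frac{1-|T|}2$;

\smallskip
\CCR $\displaystyle h_{\omega_T}(\alpha)=\frac12\Tr_G\bigl(\eta(A)-\eta(1+A)\bigr)$,
\quad where $\displaystyle A=\frac{|T|^{-1}-1}2$.

\smallskip\noindent
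Here $\eta(t)=-t\log t$, and for CCR the function under the trace is $+\infty$
on $\Ker T$.
\end{theorem}

For a unitary representation and a gauge-invariant state $\omega_A$, one has
$T=\pm i(1-2A)$ for CAR and $T=\pm i(1+2A)^{-1}$ for CCR, where $A$ may now be
unbounded. In this case $\frac12\Tr_G$ is the usual complex von Neumann trace.
For $G=\Z$ it is the integral of the fibre traces over the circle, so we
recover \cite[Theorem~1.1]{N}. For CAR and $T=0$ the entropy is
$\frac12\log2\cdot\dim_GK$. For CCR and $T=0$ we recover the known alternative,
$0$ or $\infty$, for classical Gaussian actions \cite{H}.

The next result says exactly for which other states the formula is true.

\begin{theorem}\label{t2}
Let $\phi$ be any $\alpha$-invariant state on $\CC(K)$ with covariance $T$.
Then $h_\phi(\alpha)\le h_{\omega_T}(\alpha)$. If
$h_{\omega_T}(\alpha)<\infty$, equality holds if and only if
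\begin{equation}\label{eprod}
\phi(xy)=\omega_T(x)\phi(y)\qquad\text{for all }x\in\CC(K_a),\ y\in\CC(K_s).
\end{equation}
\end{theorem}

For translations of a lattice system there is also the mean entropy $s(\phi)$,
the limit of the von Neumann entropy per site in large cubes. Lanford and
Robinson \cite{LR} showed that quasi-free states of fermions maximize it for a
given two-point function, and suggested that the maximizer is unique.
Jak\v si\'c, Pillet and Szczepanek \cite{JPS} proved this for gauge-invariant
states whose symbol lies in the Wiener algebra and takes values in $(0,1)$. The
estimate behind Theorem~\ref{t2} removes these assumptions.

\begin{corollary}\label{c3}
Every translation-invariant quasi-free state on the CAR-algebra over
$\ell^2(\Z^d)$ is the unique maximizer of the mean entropy among the
translation-invariant states with the same two-point function.
\end{corollary}

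For these quasi-free states the expression in Theorem~\ref{t1} is the mean
entropy \cite{F}. The natural extension of the theorem to arbitrary invariant
states of a lattice system would therefore be the equality
$h_\phi(\alpha)=s(\phi)$. It was proved for some states of spin systems in
\cite{CNT}, and the general question is recorded in \cite[Section~13]{AM}. Pure
states have zero dynamical entropy, so the equality would imply the
zero-entropy-density conjecture, which asserts that $s(\phi)=0$ for every
translation-invariant pure state (see \cite{FHM,FZ,LL}). Farkas and Zimbor\'as
\cite{FZ} showed that the local entropies of such states on a chain can have
arbitrarily fast sublinear growth. We show that the growth can be linear, so
that both statements are false.

\begin{theorem}\label{t4}
Consider the translation action $\alpha$ of $\Z^d$ on
$\bigotimes_{\Z^d}\Mat_q(\C)$, or on the CAR-algebra over $\ell^2(\Z^d)$, in
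which case put $q=2$. Let $0\le c<\log q$. In the weak$^*$ compact set of
invariant states with $s(\phi)\ge c$, the pure states with $s(\phi)=c$ form a
dense $G_\delta$. Each of them satisfies
\[
h_\phi(\alpha)=0,\qquad s(\phi)=c.
\]
\end{theorem}

The range of $c$ is optimal, since only the trace has mean entropy $\log q$.
Liu and van Luijk \cite{LL} proved that a translation-invariant pure state of a
spin chain satisfies Haag duality for the half-chain if and only if its mean
entropy is zero. By their theorem, our states with $c>0$ also disprove the
conjecture that this duality always holds.

\smallskip
Section~\ref{s2} collects the facts we need about entropy, quasi-free states
and von Neumann dimension. The upper bound, for all states with covariance $T$,
is proved in Section~\ref{s3}, and the lower bound in Sections~\ref{s4}
and~\ref{s5}. Section~\ref{s6} treats the case of equality and
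Corollary~\ref{c3}. Section~\ref{s7}, which can be read independently, contains
the proof of Theorem~\ref{t4}.

\section{Preliminaries}\label{s2}

We write $S(\psi)$ for the von Neumann entropy and
$S(\psi\|\phi)=\Tr\rho_\psi(\log\rho_\psi-\log\rho_\phi)$ for the relative
entropy \cite{OP}. A {\it channel} is a unital completely positive (u.c.p.) map
defined on a finite-dimensional C$^*$-algebra. For channels
$\gamma_1,\dots,\gamma_l$ into a C$^*$-algebra with a state $\phi$,
\begin{equation}\label{edef}
H_\phi(\gamma_1,\dots,\gamma_l)=\sup\Bigl\{\sum_{i_1,\dots,i_l}
\eta(\phi_{i_1\dots i_l}(1))+\sum_{j=1}^l\sum_i
S(\phi^{(j)}_i\circ\gamma_j\|\phi\circ\gamma_j)\Bigr\}.
\end{equation}
Here $\phi=\sum\phi_{i_1\dots i_l}$ runs over the finite decompositions into
positive functionals, and $\phi^{(j)}_i$ is the sum of the terms with $i_j=i$.
The following properties are standard (\cite{CNT}, \cite[Chapter~3]{NS}).

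\begin{itemize}
\item[(H1)] $H_\phi$ depends only on the set $\{\gamma_1,\dots,\gamma_l\}$. It
is increasing and subadditive in this set, and invariant under
$\phi$-preserving automorphisms.
\item[(H2)] $H_\phi(\theta\gamma_1\beta_1,\dots,\theta\gamma_l\beta_l)\le
H_{\phi\circ\theta}(\gamma_1,\dots,\gamma_l)$ for a u.c.p.\ map $\theta$ and
channels $\beta_j$.
\item[(H3)] Let $\|x\|_\phi=\phi(x^*x)^{1/2}$ and
$\|\gamma\|_\phi=\sup_{\|x\|\le1}\|\gamma(x)\|_\phi$. Given $\eps>0$ and a
bound on the dimensions of the domains, there is $\delta>0$, independent of
$l$, such that changing each of $l$ channels by at most $\delta$ in
$\|\cdot\|_\phi$ changes $H_\phi$ by at most $l\eps$.
\item[(H4)] If all the channels map into a finite-dimensional subalgebra $R$,
then $H_\phi(\gamma_1,\dots,\gamma_l)\le S(\phi|_R)$.
\end{itemize}

Suppose that $R$ is a type I factor and $\phi|_R$ is normal. Let $e\uparrow1$
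be finite rank projections commuting with the density of $\phi|_R$. A channel
$\gamma$ into $R$ is then the $\|\cdot\|_\phi$-limit of the channels
\begin{equation}\label{ecut}
x\mapsto e\gamma(x)e+\phi(\gamma(x))(1-e)\in eRe+\C(1-e).
\end{equation}
Hence (H4) holds for such $R$ too.

Fix finite sets $F_n\subset G$ with $|F_nt\triangle F_n|/|F_n|\to0$ for all
$t\in G$. The entropy of a $\phi$-preserving action is
\[
h_\phi(\alpha)=\sup_\gamma\lim_{n\to\infty}\frac1{|F_n|}
H_\phi(\alpha_g\gamma:g\in F_n).
\]
By (H1) and the Ornstein--Weiss lemma \cite[Theorem~6.1]{LW}, the limit exists
and is independent of $\{F_n\}$. By (H3) and Kaplansky's theorem (see
\cite[Lemma~2.2]{N}), the supremum is unchanged if we allow channels into the
weak closure of the algebra in the GNS-representation. It is also unchanged if
we use only channels into the members of an increasing sequence of subalgebras
with dense union.

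\medskip
For quasi-free states we refer to \cite{BR}. We abbreviate $\omega_T$ to
$\omega$. Its moments are given by Wick's rule, and for CCR
$\omega(W(f))=e^{-\|f\|^2/2}$. In any state $\phi$ with covariance $T$, the
Weyl relations give
\begin{equation}\label{eweyl}
\|W(f)-W(u)\|_\phi\le(1+\|f\|)\|f-u\|.
\end{equation}

A general quasi-free state on the Weyl algebra of an antisymmetric form
$\sigma$ is given by $W(f)\mapsto e^{im(f)-\mu(f,f)/2}$, where $m$ is linear,
$\mu$ is positive semidefinite and $\sigma(f,u)^2\le\mu(f,f)\mu(u,u)$. If the
state is invariant under a group of $\sigma$-preserving linear maps, then so
are $m$ and $\mu$. An equivariant automorphism removes $m$. By (\ref{eweyl}),
passing to the Hausdorff completion with respect to $\mu$ does not change the
von Neumann algebra. On the completion $\sigma=(T\cdot,\cdot)$, so this is the
setting of Section~\ref{s1}.

In double signs, the upper one refers to CAR and the lower one to CCR. Put
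$\lambda(t)=(1-t)/2$ for CAR, $\lambda(t)=(t^{-1}-1)/2$ for CCR, and
\[
\kappa(t)=\eta(\lambda(t))\pm\eta(1\mp\lambda(t)),\qquad
E=\frac12\int_{[0,1]}\kappa\,d\nu .
\]
The function $\kappa$ is continuous and strictly decreasing, with
$\kappa(1)=0$. Its value at $0$ is $\log2$ for CAR and $\infty$ for CCR.
Theorem~\ref{t1} states that $h_\omega(\alpha)=E$.

Let $T=J|T|$ be the polar decomposition. Then $J$ commutes with $U$ and $|T|$,
vanishes on $\Ker T$, and is a complex structure on $K\ominus\Ker T$.

For a finite-dimensional subspace $L\subset K$, let $T_L$ be the compression of
$T$ to $L$. For CCR we consider only those $L$ for which $T_L$ is invertible,
so that $\U(L)$ generates a type I factor in every regular representation. We
write $\phi_L$ for the restriction of $\phi$ to this factor, or to $\A(L)$.

\begin{lemma}\label{lfin}
Let $\phi$ have covariance $T$.

{\rm(i)} $S(\omega_L)=\frac12\Tr\kappa(|T_L|)$, with an additional term
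$\frac12\log2$ if $\dim L$ is odd.

{\rm(ii)} $S(\omega_L)-S(\phi_L)=S(\phi_L\|\omega_L)\ge0$.

{\rm(iii)} Let $M_k$ be mutually orthogonal $T$-invariant subspaces such that
the spectrum of $|T|$ on $M_k$ lies in a closed interval $I_k$. If
$L=\bigoplus L_k$ with $J$-invariant $L_k\subset M_k$, then $|T_L|$ preserves
$L_k$, and its spectrum on $L_k$ lies in $I_k$.
\end{lemma}

\begin{proof}
The normal form of $T_L$ splits $L$ into orthogonal planes on which $|T_L|$ is
a scalar $t_j$, and possibly one line in $\Ker T_L$. Each plane carries a
number operator $N_j$. It is quadratic in the fields, and so has the same mean
$\lambda_j=\lambda(t_j)$ in both states. The density of $\omega_L$ is
proportional to $\prod_j(\lambda_j/(1\mp\lambda_j))^{N_j}$, which gives (i). If
$\lambda_j=0$, both states are supported on $\Ker N_j$. Hence
$-\phi(\log\rho_{\omega_L})=S(\omega_L)$, which gives (ii). In (iii), $T_L$
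acts on $L_k$ as $J$ times the compression of $|T|$, and these two operators
commute.
\end{proof}

A {\it module} is a closed $U$-invariant subspace. A vector $f$ is
{\it bounded}, with bound $b$, if $\sum_g(u,U_gf)^2\le b^2\|u\|^2$ for all $u$.
The space $K_a$ is the closure of the set of bounded vectors, so $K_a$ and
$K_s$ are invariant under all operators commuting with $U$. By polar
decomposition, a module generated by $r$ bounded vectors is isomorphic to
$p\,\ell^2(G;\R^r)$, where $p$ is a projection commuting with left
translations. Its von Neumann dimension is the trace of the diagonal
$r\times r$ block of $p$. Every module in $K_a$ is the closure of an increasing
union of such modules, and its dimension is the limit of their dimensions.

A $J$-invariant module $M$ orthogonal to $\Ker T$ is a unitary representation.
The same statements hold for it over $\C$, and its complex von Neumann
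dimension is $\frac12\dim_GM$. In Lemmas~\ref{lspec}, \ref{lcover}
and~\ref{lpack} the field $\F$ is $\R$ or $\C$, and all subspaces, dimensions
and orthogonality are taken over $\F$.

\begin{lemma}\label{lspec}
Let $p\,\ell^2(G;\F^r)$ have von Neumann dimension $d$. Let $P_B$ be the
projection onto $\ell^2(B;\F^r)$, and let $0<\eps<1$. As the finite set $B$
becomes more and more invariant under right translations, $P_BpP_B$ has
$(d+o(1))|B|$ eigenvalues in $[1-\eps,1]$, and the sum of its other eigenvalues
is $o(|B|)$.
\end{lemma}

\begin{proof}
Put $R=P_BpP_B$, and let $k(t)$ be the $(t,e)$ block of $p$. Then
$\sum_t\|k(t)\|_2^2=d$, $\Tr R=d|B|$ and
\[
\Tr(R-R^2)=\|(1-P_B)pP_B\|_2^2=\sum_t\|k(t)\|_2^2\,|Bt\setminus B|=o(|B|).
\]
Now use $x\le x(1-x)/\eps$ for $x<1-\eps$, and $1-x\le x(1-x)/(1-\eps)$ for
$x\ge1-\eps$.
\end{proof}

\section{Upper bound for the entropy}\label{s3}

Let $\phi$ be an invariant state with covariance $T$. We prove that
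$h_\phi(\alpha)\le E$, so we assume that $E<\infty$. The first lemma is a form
of the description of von Neumann dimension by approximating subspaces, which
goes back to Voiculescu \cite{V}. For its singular case with $G=\Z$, see
\cite[Lemma~5.1]{SV}.

\begin{lemma}\label{lcover}
Let $M$ be a module over $\F$, contained in $K_a$ or in $K_s$, of von Neumann
dimension $d<\infty$. Let $X\subset M$ be finite and $\delta>0$. For all large
$n$ there is a subspace $L\subset M$ such that $\dim L\le(d+\delta)|F_n|$ and
$\dist(U_gx,L)\le\delta$ for all $g\in F_n$, $x\in X$.
\end{lemma}

\begin{proof}
Let $M\subset K_a$. After perturbing $X$ slightly and shrinking $M$, we may
assume that $M=p\,\ell^2(G;\F^r)$ and that $x=pu_x$ for $x\in X$, with $u_x$
supported in a finite set $\Sigma\ni e$. Put $B=F_n\Sigma$. These sets are
again F{\o}lner, and $|B|/|F_n|\to1$. Let $Q$ be the spectral projection of
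$pP_Bp$ for $[\frac12,1]$. The operators $pP_Bp$ and $P_BpP_B$ have the same
nonzero eigenvalues. So, by Lemma~\ref{lspec}, $Q$ has rank $(d+o(1))|F_n|$,
and
\[
\sum_{g\in F_n}\|(1-Q)U_gx\|^2\le b^2\|(1-Q)pP_B\|_2^2=o(|F_n|),
\]
where $b$ is a bound of $u_x$. Thus only $o(|F_n|)$ of the vectors $U_gx$ are
farther than $\delta$ from the range of $Q$. Adding them to this range gives
$L$.

Let $M\subset K_s$, so that $d=0$. It is enough to treat one vector $x\ne0$.
For finitely supported $a$, put $\Theta a=\sum_ga(g)U_gx$. Let $\Gamma$ be the
closure of the graph of $\Theta$ in $\ell^2(G;\F)\oplus M$. The projection onto
$\Gamma$ is equivariant. Its corner $\ell^2(G;\F)\to M$ sends $\delta_e$ to a
bounded vector, and therefore vanishes. So the projection is diagonal, and
$(0,x)\in\Gamma$.

Put $C=2\|x\|^2/\delta$ and choose $a$ with
$\|x-\Theta a\|+C^{1/2}\|a\|\le\delta$. Let $\Theta_B$ be the restriction of
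$\Theta$ to $\ell^2(B;\F)$, where $B=F_n\,{\rm supp}\,a$. Let $Q$ be the
spectral projection of $\Theta_B\Theta_B^*$ for $(C,\infty)$. For large $n$ its
rank is at most $|B|\|x\|^2/C\le\delta|F_n|$. For $g\in F_n$,
\[
\|(1-Q)U_gx\|\le\|x-\Theta a\|+\|(1-Q)\Theta_B\|\,\|a\|\le\delta.\qedhere
\]
\end{proof}

Call a sequence of finite-dimensional subspaces $L_n\subset K$
{\it approximating} if $L_n=(L_n\cap K_a)\oplus(L_n\cap K_s)$, if $T_{L_n}$ is
invertible in the case of CCR, and if
\[
\max_{g\in F_n}\dist(U_gf,L_n)\to0\qquad\text{for every }f\in K.
\]

\begin{proposition}\label{pup}
For CCR, assume that $\Ker T=0$.

{\rm(i)} There is an approximating sequence with
$\limsup_nS(\omega_{L_n})/|F_n|\le E$.

{\rm(ii)} For every approximating sequence,
$h_\phi(\alpha)\le\liminf_nS(\phi_{L_n})/|F_n|$.
\end{proposition}

\begin{proof}
(i) Fix a finite set $X\subset K$ and $\eps>0$. Partition $[0,1]$ into $\{0\}$,
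$\{1\}$ and countably many intervals with closures in $(0,1)$, on each of which
$\sup\kappa\le(1+\eps)\inf\kappa$. Intersecting the corresponding spectral
subspaces of $|T|$ with $K_a$ and $K_s$, we decompose $K$ into modules $M_i$.
Up to an error $\eps$, the set $X$ lies in the sum of finitely many of them.

Consider one of these finitely many modules. If $|T|=1$ on it, take the complex
span of the $F_n$-translates of the components of $X$ in $M_i$. This subspace
contributes no entropy, since $\kappa(1)=0$. Otherwise $\dim_GM_i<\infty$,
because $E<\infty$. We then apply Lemma~\ref{lcover} to the components of $X$
with a sufficiently small $\delta$, over $\R$ if $M_i\subset\Ker T$ and over
$\C$ if not. By Lemma~\ref{lfin}(i) and (iii), for large $n$ the sum $L$ of the
resulting subspaces satisfies
\[
S(\omega_L)\le((1+\eps)E+\eps)|F_n|,\qquad
\dist(U_gx,L)\le2\eps\quad(g\in F_n,\ x\in X).
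\]
Now let $\eps\to0$ and let $X$ increase to a dense set, sufficiently slowly as
$n\to\infty$.

(ii) Let $P_n$ be the projection onto $L_n$. For a family of channels $\gamma$
that suffices to compute the entropy, we find channels $\gamma_{n,g}$ into
$\CC(L_n)$ with $\max_{g\in F_n}\|\alpha_g\gamma-\gamma_{n,g}\|_\phi\to0$. The
assertion then follows from (H3) and (H4).

\CAR It suffices to take for $\gamma$ the inclusion of $\A(V)$, where
$\dim V<\infty$. For large $n$, the isometric part of $P_nU_g|_V$ is an
isometry $V\to L_n$. Its distance from $U_g|_V$ tends to zero uniformly in
$g\in F_n$. Let $\gamma_{n,g}$ be the homomorphism it induces.

\CCR As in \cite[Section~3]{N}, we use Voiculescu's maps. Let ${\rm tr}$ be the
trace on $\U(K)$ that vanishes on all $W(f)$ with $f\ne0$. For a finite set
$X\subset K$, define u.c.p.\ maps between $\U(K)$ and the matrices indexed by
$X$:
\[
j_X(a)=\bigl({\rm tr}(W(x)^*aW(y))\bigr)_{x,y},\qquad
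i_X(e_{xy})=|X|^{-1}W(x)W(y)^*.
\]
Then $i_Xj_X(W(f))=|X|^{-1}|X\cap(X-f)|\,W(f)$. Hence $i_Xj_X\to{\rm id}$
pointwise in norm along a F{\o}lner net of the discrete abelian group $K$. By
(H2) and (H3) it suffices to take $\gamma=i_X$. Put
$\gamma_{n,g}(e_{xy})=|X|^{-1}W(P_nU_gx)W(P_nU_gy)^*$. The required convergence
follows from the Weyl relations and (\ref{eweyl}).
\end{proof}

Together with Lemma~\ref{lfin}(ii), this gives, for the sequence in (i),
\begin{equation}\label{eup}
h_\phi(\alpha)+\Delta\le E,\qquad\text{where }
\Delta=\liminf_{n\to\infty}\frac{S(\phi_{L_n}\|\omega_{L_n})}{|F_n|}\ge0.
\end{equation}
The following lemma extends the inequality $h_\phi(\alpha)\le E$ to CCR with
$\Ker T\ne0$.

\begin{lemma}\label{lker}
For CCR, put $K_0=\Ker T$ and $\tilde K=K\oplus K_0$. Then $\tilde K_a=K_a$.
For $0<\eps<1$ there are an injective covariance $T_\eps$ on $\tilde K$, whose
compression to $K$ is $T$ and whose value of $E$ is the same, and an invariant
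state $\phi_\eps$ with covariance $T_\eps$, such that $\phi_\eps\to\phi$
pointwise on $\U(K)$ and
\[
h_\phi(\alpha)\le\liminf_{\eps\to0}h_{\phi_\eps}(\alpha).
\]
\end{lemma}

\begin{proof}
Since $E<\infty$, we have $K_0\subset K_s$, whence $\tilde K_a=K_a$. Write
$\tilde K=(K\ominus K_0)\oplus K_0\oplus K_0$, and put
$T_\eps(f,u,v)=(Tf,-\eps v,\eps u)$. Define
$\theta_\eps\colon\U(\tilde K)\to\U(K)$ by
\[
\theta_\eps(W(f,u,v))=e^{-(\eps\|u\|^2+\|v\|^2)/2}\,W(f+\sqrt{1-\eps}\,u).
\]
This is the homomorphism $W(f,u,v)\mapsto W(f+\sqrt{1-\eps}\,u)\otimes W(0,u,v)$
followed by a quasi-free state on the second factor. That state exists because
$\eps^2\le\eps$. So $\theta_\eps$ is u.c.p.\ and equivariant, and
$\phi_\eps=\phi\circ\theta_\eps$ has covariance $T_\eps$. By (\ref{eweyl}),
$\|\theta_\eps(x)-x\|_\phi\to0$ for $x\in\U(K)$. It remains to apply (H2) and
(H3).
\end{proof}

\section{Lower bound for the entropy: basic estimate}\label{s4}

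Let $\CC_e(K)$ denote the even part of $\A(K)$ for CAR, and all of $\U(K)$ for
CCR. In this section $H_\omega$ is computed in $\CC_e(K)''$. As in \cite{N}, we
use occupation numbers of approximate eigenvectors of the covariance.

Fix $\tau\in(0,\frac12)$ and disjoint intervals $I_1,\dots,I_r\subset[\tau,1]$
with left endpoints $t_1,\dots,t_r$. Put $M_k=1_{I_k}(|T|)K$. For CAR we also
put $M_0=\Ker T$ and $t_0=0$. A {\it mode of type $k$} is an orthonormal pair
$\ff=(f,f^\sharp)$ in $M_k$, with $f^\sharp=Jf$ if $k\ge1$.

Set $\Psi(f)=\Phi(f)$ for CAR and $\Psi(f)=\Phi(|T|^{-1/2}f)$ for CCR. In the
latter case $[\Psi(f),\Psi(u)]=2i(Jf,u)$. So in both cases
\[
a(\ff)=\tfrac12(\Psi(f)+i\Psi(f^\sharp))
\]
is a normalized annihilation operator, and the number operators
$N(\ff)=a(\ff)^*a(\ff)$ of mutually orthogonal modes commute. Given $m\ge1$,
let $\gamma_\ff\colon\C^{m+1}\to\CC_e(K)''$ be the channel formed by the
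spectral projections of $\min(N(\ff),m)$.

\begin{proposition}\label{pbasic}
Given $\tau$ and $\eps>0$, there are $m\ge1$ and $\delta>0$ with the following
property. Suppose that the intervals $I_k$ have length at most $\delta$. Let
$\ff_1,\dots,\ff_l$ be mutually orthogonal modes of types $k(1),\dots,k(l)$.
For each $j$, let $\yy_j$ be a mode of type $k(j)$ whose two vectors are within
$\delta$ of those of $\ff_j$. Then
\[
H_\omega(\gamma_{\yy_1},\dots,\gamma_{\yy_l})\ge
\sum_{j=1}^l\bigl(\kappa(t_{k(j)})-\eps\bigr).
\]
\end{proposition}

\begin{proof}
We use the doubling construction of Araki--Woods and Araki--Wyss (see
\cite{BR}). Adjoin a second copy $\Phi'(f)$ of the fields. For CAR it
anticommutes with the first copy. For CCR it commutes with the first copy and
has the opposite commutator. Put $D=(1-|T|^2)^{1/2}$, and let $\zeta=i$ for CAR
and $\zeta=1$ for CCR. Extend $\omega$ to a quasi-free state $\hat\omega$ by
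\[
\hat\omega(\Phi'(f)\Phi'(u))=(f,u)-i(Tf,u),\qquad
\hat\omega(\Phi(f)\Phi'(u))=\zeta(Df,u).
\]
This two-point function is positive, because $1+iT$, $1-iT$ and $D$ are
commuting positive operators with $(1+iT)(1-iT)=D^2$.

Define $\Psi'$ from $\Phi'$ as above, and put
\[
a'_j=\tfrac12(\Psi'(f_j)-i\Psi'(f_j^\sharp)),\quad N'_j=a_j'^*a'_j,\quad
Y_j=\min(N'_j,m),\quad Z_j=\min(N(\yy_j),m).
\]
The $Y_j$ commute with each other and with the first copy. Their joint spectral
projections $e_{i_1\dots i_l}$ therefore give a decomposition
$\omega=\sum\hat\omega(\,\cdot\,e_{i_1\dots i_l})$. Inserting it in
(\ref{edef}), we get
\begin{equation}\label{eshannon}
H_\omega(\gamma_{\yy_1},\dots,\gamma_{\yy_l})\ge
H(Y_1,\dots,Y_l)-\sum_jH(Y_j|Z_j),
\end{equation}
where the terms on the right are Shannon entropies in the state $\hat\omega$.

We first choose $m$ so that $H(N'_j|Y_j)\le\eps/3$. For CAR take $m=1$. For
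CCR, $N'_j$ has a geometric distribution with mean at most $\lambda(\tau)$, so
there is such an $m$ depending only on $\tau$ and $\eps$.

The $N'_j$ generate an atomic maximal abelian subalgebra of the type I factor
generated by $a'_1,\dots,a'_l$. So their joint Shannon entropy is at least the
von Neumann entropy of $\hat\omega$ on this factor. The factor is generated by
the fields $\Phi'(u)$, $u\in L$, where $L$ is the span of the modes $\ff_j$ for
CAR, and the image of this span under $|T|^{-1/2}$ for CCR. Apply
Lemma~\ref{lfin}(i) and (iii) to $L$ and the covariance $-T$. Since $\kappa$ is
uniformly continuous on $[\tau,1]$, we find for small $\delta$ that
\begin{equation}\label{ejoint}
H(Y_1,\dots,Y_l)\ge H(N'_1,\dots,N'_l)-\frac{l\eps}3
\ge\sum_j\Bigl(\kappa(t_{k(j)})-\frac{2\eps}3\Bigr).
\end{equation}

It remains to estimate $H(Y_j|Z_j)$. Write $a=a(\yy_j)$, $a'=a'_j$,
$\mu=\hat\omega(a^*a)$, $\mu'=\hat\omega(a'^*a')$ and $t=t_{k(j)}$. The number
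operators are integer valued, so the probability that $Y_j\ne Z_j$ is at most
$\hat\omega((a^*a-a'^*a')^2)$. We have $\hat\omega(a^2)=\hat\omega(a'^2)=0$, so
by Wick's rule this expectation equals
\begin{equation}\label{ewick}
(\mu-\mu')^2+\mu(1\mp\mu)+\mu'(1\mp\mu')
-2|\hat\omega(aa')|^2\pm2|\hat\omega(a^*a')|^2.
\end{equation}
If $\yy_j=\ff_j$ and $|T|=t$ on $M_{k(j)}$, then $\mu=\mu'=\lambda(t)$ and
$\hat\omega(a^*a')=0$. Moreover, $|\hat\omega(aa')|^2$ is then $(1-t^2)/4$ for
CAR and $(1-t^2)/(4t^2)$ for CCR. In both cases this is
$\lambda(t)(1\mp\lambda(t))$, so (\ref{ewick}) vanishes.

In general, the four two-point functions differ from these values by an amount
that tends to zero with $\delta$, at a rate depending only on $\tau$. The same
is then true of (\ref{ewick}). By Fano's inequality, $H(Y_j|Z_j)\le\eps/3$ for
small $\delta$. Together with (\ref{eshannon}) and (\ref{ejoint}), this proves
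the proposition.
\end{proof}

\section{Lower bound for the entropy: end of the proof}\label{s5}

We need the quasi-tiling theorem of Ornstein and Weiss \cite{OW} in the
following form. For $\eps>0$ there are finitely many finite sets $B_i\ni e$, as
invariant under right translations as we please, such that every $F_n$ with
large $n$ contains disjoint translates $gB_i$ covering at least
$(1-\eps)|F_n|$ points. (The almost disjoint tiles of \cite{OW} are made
disjoint by passing to large subsets, and only finitely many shapes arise.)

\begin{lemma}\label{lpack}
Let $M$ be a module over $\F$ of von Neumann dimension greater than $d>0$, and
let $\delta>0$. There is a finite set $X$ of unit vectors in $M$ with the
following property. For all large $n$ one can find an orthonormal system
$f_1,\dots,f_l$ in $M$, elements $g_j\in F_n$ and vectors $x_j\in X$ such that
\[
l\ge d|F_n|,\qquad\|f_j-U_{g_j}x_j\|\le\delta .
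\]
In addition, $l$ is even, $g_{2j-1}=g_{2j}$ and $x_{2j-1}\perp x_{2j}$.
\end{lemma}

\begin{proof}
Passing to a submodule, we may assume that $M=p\,\ell^2(G;\F^r)$ and that its
dimension exceeds some $d'>d$. Take $\eps>0$ with $(1-\eps)d'\ge d$ and
$\eps^{1/2}+\eps\le\delta$. By Lemma~\ref{lspec} we can choose the tiles so
that each $P_{B_i}pP_{B_i}$ has an orthonormal family of eigenvectors with
eigenvalues at least $1-\eps$, whose cardinality is even and at least
$d'|B_i|$. Let $X$ consist of the vectors $pv/\|pv\|$, where $v$ runs over
these families. The vectors of $X$ that come from one tile are mutually
orthogonal.

Take a quasi-tiling of $F_n$. For each of its tiles $gB_i$, translate the
family of $B_i$ by $g\in F_n$. Listing the vectors tile by tile, we get an
orthonormal system $v_1,\dots,v_l$ in $\ell^2(G;\F^r)$ with $l\ge d|F_n|$.
Moreover, $\|pv_j\|^2\ge1-\eps$ and $pv_j/\|pv_j\|=U_{g_j}x_j$, where $g_j$ and
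$x_j$ have the additional properties required.

Define a contraction $\Theta\colon\F^l\to M$ by $\Theta\delta_j=pv_j$. The
space $M$ is infinite-dimensional, so $\Theta=V|\Theta|$ for an isometry
$V\colon\F^l\to M$. The vectors $f_j=V\delta_j$ are orthonormal, and
\[
\|f_j-pv_j\|^2=\|(1-|\Theta|)\delta_j\|^2\le
((1-|\Theta|^2)\delta_j,\delta_j)\le\eps.
\]
Normalizing $pv_j$ moves it by at most $\eps$.
\end{proof}

\begin{proposition}\label{plow}
If an invariant state $\phi$ satisfies {\rm(\ref{eprod})}, then
$h_\phi(\alpha)\ge E$.
\end{proposition}

\begin{proof}
There is a $\phi$-preserving conditional expectation onto $\CC_e(K_a)$. For CCR
it is the slice map given by $\phi|_{\U(K_s)}$. For CAR we first average over
the automorphism induced by $-1\oplus1$, whose fixed point algebra is
$\CC_e(K_a)\otimes\A(K_s)$, and then slice. By (H2) we may therefore assume
that $K=K_a$, and estimate the entropy $h$ of $(\CC_e(K),\omega,\alpha)$.

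Fix $\tau$ and $\eps$ with $2\eps<\kappa(1-\tau)$, and take $m$ and $\delta$
from Proposition~\ref{pbasic}. Partition $[\tau,1-\tau]$ into intervals $I_k$
of length at most $\delta$. For each $M_k\ne0$, including $M_0$ for CAR, choose
$0<d_k<\frac12\dim_GM_k$. Apply Lemma~\ref{lpack} to each $M_k$. For $k\ge1$ we
do this over $\C$, and every vector gives a mode. For $k=0$ we do it over $\R$,
and pair consecutive vectors.

We obtain a finite set $\mathcal X$ of modes and, for large $n$, mutually
orthogonal modes $\ff_1,\dots,\ff_l$, at least $d_k|F_n|$ of which have type
$k$. Each $\ff_j$ is within $\delta$ of a mode $\yy_j=U_{g_j}\xx_j$, where
$g_j\in F_n$ and $\xx_j\in\mathcal X$. Note that
$\gamma_{\yy_j}=\alpha_{g_j}\gamma_{\xx_j}$.

The channels $\gamma_\xx$, $\xx\in\mathcal X$, map into one finite-dimensional
algebra for CAR, and into one type I factor for CCR. By (\ref{ecut}), in both
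cases they are approximated as well as we please by channels into a single
finite-dimensional subalgebra $R$, which does not depend on $n$. Let $\gamma$
be the inclusion of $R$. For a good enough approximation, (H1)--(H3) and
Proposition~\ref{pbasic} give
\[
H_\omega(\alpha_g\gamma:g\in F_n)\ge
H_\omega(\gamma_{\yy_1},\dots,\gamma_{\yy_l})-l\eps\ge
|F_n|\sum_kd_k(\kappa(t_k)-2\eps).
\]
Let $d_k\uparrow\frac12\dim_GM_k$. Since $\kappa$ is decreasing, we get
$h\ge\frac12\int(\kappa-2\eps)\,d\nu$, where the integral is over
$[\tau,1-\tau]$, together with $\{0\}$ for CAR. Letting $\eps\to0$ and then
$\tau\to0$ proves that $h\ge E$, except for CCR with $\nu(\{0\})>0$.

In that case the $\Phi(f)$, $f\in\Ker T$, are jointly Gaussian variables
affiliated with the center. Let $\chi\colon\R\to\{1,\dots,m\}$ label $m$
intervals of equal standard Gaussian measure. Choose $\delta$ so that
$H(\chi(\Phi(f))\,|\,\chi(\Phi(y)))\le1$ for all unit vectors $f,y\in\Ker T$
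with $\|f-y\|\le\delta$. Apply Lemma~\ref{lpack} to $\Ker T$, with
$0<d<\nu(\{0\})$. The variables $Y_j=\chi(\Phi(f_j))$ are central, independent
and uniformly distributed. The variables $Z_j=\chi(\Phi(U_{g_j}x_j))$ lie in
$F_n$-translates of one finite-dimensional algebra. As in (\ref{eshannon}), we
get $h\ge d(\log m-1)$ for all $m\ge3$. Hence $h=\infty=E$.
\end{proof}

The state $\omega$ satisfies (\ref{eprod}). So Proposition~\ref{plow} and the
upper bound of Section~\ref{s3} prove Theorem~\ref{t1}. They also prove the
inequality in Theorem~\ref{t2} and the sufficiency of (\ref{eprod}) for
equality.

\section{The case of equality}\label{s6}

We show that the term $\Delta$ in (\ref{eup}) controls the deviation from
(\ref{eprod}). For bounded selfadjoint $Y$,
\begin{equation}\label{egibbs}
\phi(Y)\le S(\phi\|\omega)+\log\omega(e^Y).
\end{equation}
This follows from the classical inequality by restriction to the algebra
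generated by $Y$. We combine it with sub-Gaussian bounds, as in the theory of
transportation inequalities \cite{BoG}. The bounds we prove require no decay of
correlations.

For CAR we need Wick products. The state $\hat\omega$ of Section~\ref{s4} is a
Fock state, because its covariance has square $-1$. So there is a real linear
isometry $V$ of $K$ into a complex Hilbert space $\HH$ such that $\omega$ is
the vacuum state in the representation $\Phi(f)=c(Vf)+c^*(Vf)$ on the Fock
space over $\HH$.

Let $w(f_1,\dots,f_k)$ be the normally ordered product of
$\Phi(f_1),\dots,\Phi(f_k)$. It is a signed sum of $2^k$ monomials, each with
its creation operators on the left. By Wick's theorem it equals
$\Phi(f_1)\cdots\Phi(f_k)$ plus a combination of shorter products, whose
coefficients are polynomials in the $\omega(\Phi(f_i)\Phi(f_j))$. In
particular, it lies in the algebra generated by the $\Phi(f_i)$, is multilinear
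and norm continuous, and satisfies
$\alpha_g(w(f_1,\dots,f_k))=w(U_gf_1,\dots,U_gf_k)$.

\begin{lemma}\label{lconc}
Let $\phi$ be an invariant state, with covariance $T$ in the case of CCR. Let
$\{L_n\}$ be an approximating sequence, and define $\Delta$ as in
{\rm(\ref{eup})}. Let $f$ be a bounded vector with bound $b>0$.

\smallskip
\CAR If $k\ge1$ and $\|f_2\|,\dots,\|f_k\|\le1$, then
\[
|\phi(w(f,f_2,\dots,f_k))|^2\le k4^{k+1}b^2\Delta.
\]

\CCR If $u\in K_s$, then
\[
|\phi(W(f+u))-\omega(W(f))\phi(W(u))|^2\le4b^2e^{\|f\|^2+\|u\|^2}\Delta.
\]
\end{lemma}

\begin{proof}
Write $F=F_n$ and $L=L_n$, and let $P$ be the projection onto $L$. Fix $z\in\C$
with $|z|=1$.

\CAR Consider the selfadjoint element
\[
X=\Rp\Bigl(z\sum_{g\in F}w(PU_gf,PU_gf_2,\dots,PU_gf_k)\Bigr)\in\A(L).
\]
Put $v_g=VPU_gf$. Treating real and imaginary parts separately, we see that
$\sum_g|\langle v,v_g\rangle|^2\le2b^2\|v\|^2$ for $v\in\HH$. Hence
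$\sum_gc^*(v_g)c(v_g)$ is at most $2b^2$ times the number operator. Let $\Pi_r$
be the projection onto the vectors with at most $r$ particles. For any
contractions $y_g$, the Cauchy--Schwarz inequality gives
\[
\Bigl\|\sum_{g\in F}y_gc(v_g)\Pi_r\Bigr\|\le(2b^2r|F|)^{1/2}.
\]

In a normally ordered monomial, $c(v_g)$ can be moved to the right end, and
$c^*(v_g)$ to the left end, at the cost of a sign. So each of the $2^k$ sums of
monomials has the form $\sum y_gc(v_g)$ or is the adjoint of such a sum. Thus
$\|\Pi_rX\Pi_r\|\le2^k(2b^2r|F|)^{1/2}$. The operator $X$ raises the number of
particles by at most $k$. Writing $\Omega$ for the vacuum and $C=2k4^kb^2$, we
obtain
\[
\omega(X^{2m})=\|X^m\Omega\|^2\le\prod_{j=1}^m\|\Pi_{jk}X\Pi_{jk}\|^2
\le(C|F|)^mm!.
\]
Therefore $\omega(\exp(X^2/(2C|F|)))\le2$, and by (\ref{egibbs})
\[
\phi(X)^2\le\phi(X^2)\le2C|F|\bigl(S(\phi_L\|\omega_L)+\log2\bigr).
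\]
As $n\to\infty$, $\phi(X)/|F|\to\Rp(z\phi(w(f,f_2,\dots,f_k)))$. Divide by
$|F|^2$, pass to the limit and maximize over $z$.

\CCR Let $W'(v)$, $v\in L$, be Weyl operators for the opposite form, with the
state $\omega'(W'(v))=e^{-\|v\|^2/2}$. Then $v\mapsto W(v)\otimes W'(v)$ is a
continuous unitary representation of the group $L$. Its spectral measure in the
state $\phi_L\otimes\omega'$ is a probability measure $\mu_\phi$ on $L$, with
\[
\int e^{i(\xi,v)}d\mu_\phi(\xi)=e^{-\|v\|^2/2}\phi(W(v)).
\]
The measure $\mu_\omega$ is Gaussian with covariance twice the identity. By
monotonicity of relative entropy,
$S(\mu_\phi\|\mu_\omega)\le S(\phi_L\|\omega_L)$.

Put $f_g=PU_gf\in L\cap K_a$ and $u_g=PU_gu\in L\cap K_s$, and define
\[
X(\xi)=\Rp\Bigl(z\sum_{g\in F}
\bigl(e^{i(\xi,f_g)}-e^{-\|f_g\|^2}\bigr)e^{i(\xi,u_g)}\Bigr).
\]
Fix the component of $\xi$ in $L\cap K_s$. As a function of the other
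component, $X$ has Gaussian mean zero and Lipschitz constant at most
$b|F|^{1/2}$. The Gaussian concentration inequality \cite{L} says that a
centered $1$-Lipschitz function of a standard Gaussian vector has Laplace
transform at most $e^{t^2/2}$. Hence
$\int e^{tX}d\mu_\omega\le e^{t^2b^2|F|}$ for all real $t$. Applying
(\ref{egibbs}) to $tX$ and optimizing over $t$, we get
\[
\Bigl(\int X\,d\mu_\phi\Bigr)^2\le4b^2|F|\,S(\phi_L\|\omega_L).
\]
By (\ref{eweyl}) and invariance,
\[
\frac1{|F|}\int X\,d\mu_\phi\to e^{-(\|f\|^2+\|u\|^2)/2}
\Rp\Bigl(z\bigl[\phi(W(f+u))-e^{-\|f\|^2/2}\phi(W(u))\bigr]\Bigr),
\]
and we conclude as before.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{t2}]
Suppose that $h_\phi(\alpha)=E<\infty$.

\CAR By (\ref{eup}), $\Delta=0$. By Lemma~\ref{lconc} and continuity, $\phi$
vanishes on every Wick product whose first argument lies in $K_a$. For
$f_i\in K_a$ and $u_j\in K_s$ the mixed two-point functions vanish, so
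\[
w(f_1,\dots,f_k)\,w(u_1,\dots,u_l)=w(f_1,\dots,f_k,u_1,\dots,u_l).
\]
Thus both sides of (\ref{eprod}) are zero for $x=w(f_1,\dots,f_k)$ with $k\ge1$
and $y=w(u_1,\dots,u_l)$ with $l\ge0$. Together with $1$, Wick products span
dense subspaces of the two algebras, so (\ref{eprod}) follows.

\CCR Let $f$ be bounded and $u\in K_s$. If $\Ker T=0$, then (\ref{eup}) and
Lemma~\ref{lconc} give, for every invariant state $\phi$ with covariance $T$,
\[
h_\phi(\alpha)+\frac{e^{-\|f\|^2-\|u\|^2}}{4b^2}\,
|\phi(W(f+u))-\omega(W(f))\phi(W(u))|^2\le E.
\]
If $\Ker T\ne0$, apply this to the states $\phi_\eps$ of Lemma~\ref{lker} and
let $\eps\to0$; the same inequality results. For our state the second term must
vanish. By (\ref{eweyl}) it then vanishes for all $f\in K_a$, and this is
(\ref{eprod}).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c3}]
Here $K=K_a=\ell^2(\Z^d;\R^2)$. Take $F_n=[-n,n]^d\cap\Z^d$, and let $L_n$
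consist of the functions supported in $[-n-\sqrt n,n+\sqrt n]^d$. This sequence
is approximating, and Lemma~\ref{lfin}(ii) gives $\Delta=s(\omega)-s(\phi)$. So
$s(\phi)\le s(\omega)$. In the case of equality, Lemma~\ref{lconc} shows that
$\phi$ vanishes on all Wick products of positive length, that is,
$\phi=\omega$.
\end{proof}

In \cite{LR} and \cite{JPS} the state $\omega$ is gauge-invariant, and only the
values $\phi(a^*(f)a(u))$ are prescribed. The proof covers this formulation as
well. Indeed, the $L_n$ are complex subspaces of $\ell^2(\Z^d)$, so the density
of $\omega_{L_n}$ is built from number operators $a^*(f)a(f)$, and
Lemma~\ref{lfin}(ii) uses only their means.

\section{Pure states with positive mean entropy}\label{s7}

We now prove Theorem~\ref{t4}. Put $\Lambda_l=\{0,\dots,l-1\}^d$. For an
invariant state,
\[
s(\phi)=\lim_ll^{-d}S(\phi|_{\Lambda_l})=\inf_ll^{-d}S(\phi|_{\Lambda_l}),
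\]
and $s$ is affine and upper semicontinuous. For CAR, invariant states are even,
and even states on disjoint regions have a product state, whose entropy is
additive. For these facts see \cite[Section~6.2]{BR} and \cite{AM}.

The density of the pure states among all invariant states of a spin chain is
due to Fannes, Nachtergaele and Werner \cite{FNW}. To keep the entropy large,
we use subspaces of exponentially large dimension on which local observables
compress almost to scalars. Such subspaces are approximate quantum
error-detecting codes, and the idea of obtaining them from translation
invariance appears in \cite{BCSB}.

\begin{lemma}\label{lcode}
Let $\phi$ be an invariant state with $s(\phi)>c\ge0$. Let $\mathcal X$ be a
finite set of local elements of norm at most one, and let $\eps>0$. There is an
invariant state $\phi'$ such that $c\le s(\phi')<c+\eps$ and
\begin{equation}\label{ecode}
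|\psi(a)-\psi(1)\phi(a)|\le\eps
\end{equation}
for all $a\in\mathcal X$ and all functionals $\psi$ with $0\le\psi\le\phi'$.
\end{lemma}

\begin{proof}
Call the cubes $\Lambda_l+x$, $x\in l\Z^d$, {\it cells}. Choose $l$ so large
that, for each $a\in\mathcal X$ and every $m\ge1$, the element $\alpha_x(a)$ is
localized in a single cell of $\Lambda_{lm}$ for all but a proportion $\eps/4$
of the points $x\in\Lambda_{lm}$.

Let $e_1,\dots,e_Q$, where $Q=q^{l^d}$, be an orthonormal eigenbasis for the
density of $\phi|_{\Lambda_l}$, with eigenvalues $p_1,\dots,p_Q$. Then
$\sum_i\eta(p_i)>cl^d$. For CAR the density is even, and we choose each $e_i$
of definite parity.

The cube $\Lambda_{lm}$ consists of $M=m^d$ cells, and its algebra is the full
matrix algebra of $(\C^Q)^{\otimes M}$. For CAR we make this identification by
the Jordan--Wigner transformation, listing the sites cell by cell and in the
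same order within each cell. An even element localized in the $j$-th cell then
acts only on the $j$-th factor, as every such element does for spins.

Choose integers $n_i\ge0$ with $\sum n_i=M$ and $|n_i-Mp_i|\le1$. Let
$\mathcal W$ be the span of the tensors $e_{i_1}\otimes\dots\otimes e_{i_M}$ in
which each index $i$ occurs exactly $n_i$ times. Let
$\mathcal W_0\subset\mathcal W$ be the space of vectors fixed by the cyclic
permutation of the $M$ factors. Counting orbits, we find
\[
\dim\mathcal W_0\ge\frac1M\,\frac{M!}{n_1!\cdots n_Q!}
=\exp\Bigl(M\sum_i\eta(p_i)+o(M)\Bigr).
\]
So for large $m$ we can choose a subspace of $\mathcal W_0$ of dimension
$\lceil e^{c(lm)^d}\rceil$. Let $P$ be the projection onto it.

For $b\in\Mat_Q(\C)$, let $b_j$ denote its copy on the $j$-th factor. By cyclic
invariance, $Pb_jP$ does not depend on $j$. The off-diagonal entries of $b$
change the multiplicities of the indices, and so compress to zero on
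$\mathcal W$. Therefore
\[
Pb_jP=P\Bigl(\frac1M\sum_{k=1}^Mb_k\Bigr)P
=\Bigl(\sum_i\frac{n_i}M(be_i,e_i)\Bigr)P.
\]
For CAR, all vectors of $\mathcal W$ have the same parity. Hence $P$ is even,
and $PbP=0=\phi(b)$ for odd $b$. In all cases we obtain
\begin{equation}\label{escalar}
\|PbP-\phi(b)P\|\le\frac QM\|b\|
\qquad\text{for $b$ localized in one cell of }\Lambda_{lm}.
\end{equation}
Fix $m$ so large that also $Q/M\le\eps/2$ and $(lm)^{-d}\log2<\eps$.

Let $\sigma$ be the product, over the cubes $\Lambda_{lm}+x$ with $x\in lm\Z^d$,
of the translates of the state with density $P/\Tr P$. Put
\[
\sigma_x=\sigma\circ\alpha_x,\qquad
\phi'=(lm)^{-d}\sum_{x\in\Lambda_{lm}}\sigma_x.
\]
The state $\phi'$ is invariant. Each $\sigma_x$ has mean entropy
$(lm)^{-d}\log\Tr P\in[c,c+\eps)$. So does $\phi'$, since its local entropies
differ from the averages of those of the $\sigma_x$ by at most $d\log(lm)$.

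Any two of the states $\sigma_x$ are equal or disjoint. Indeed, suppose that
$\sigma_x(b)\ne\sigma_y(b)$ for a local element $b$, which for CAR we may take
to be even. Consider the averages of $\alpha_v(b)$ over $v\in lm\Lambda_n$.
Their variances in $\sigma_x$ and $\sigma_y$ tend to zero, and they
asymptotically commute with every local element. So in the two
GNS-representations they converge strongly to the different scalars
$\sigma_x(b)$ and $\sigma_y(b)$. Hence these representations have no nonzero
intertwiner.

Now let $0\le\psi\le\phi'$. This functional is given by a positive contraction
in the commutant of the direct sum of the GNS-representations of the distinct
$\sigma_x$. By disjointness the contraction is block diagonal. Hence
\[
\psi=(lm)^{-d}\sum_{x\in\Lambda_{lm}}\psi_x\circ\alpha_x,
\qquad\text{where }0\le\psi_x\le\sigma.
\]
Since $\sigma(1-P)=0$, we have $\psi_x=\psi_x(P\cdot P)$. If $a\in\mathcal X$
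and $\alpha_x(a)$ is localized in one cell of $\Lambda_{lm}$, then
(\ref{escalar}) gives
\[
|\psi_x(\alpha_x(a))-\psi_x(1)\phi(a)|\le\eps/2.
\]
For the other $x$, whose proportion is at most $\eps/4$, the left side is at
most $2$. Averaging over $x$ gives (\ref{ecode}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t4}]
Since $s$ is upper semicontinuous, the set $\mathcal S_c$ of invariant states
with $s(\phi)\ge c$ is compact and metrizable. Mixing with the trace shows that
the states with $s(\phi)>c$ are dense in it.

For a local element $a$, put
\[
\delta_a(\phi)=\max\{|\psi(a)-\psi(1)\phi(a)|:0\le\psi\le\phi\},
\]
where $\psi$ is not required to be invariant. This function is upper
semicontinuous. Indeed, if $\phi_n\to\phi$ and $0\le\psi_n\le\phi_n$, then
every weak$^*$ cluster point $\psi$ of $\{\psi_n\}$ satisfies
$0\le\psi\le\phi$.

Let $a_1,a_2,\dots$ be local elements of norm at most one with dense span. A
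state $\phi$ is pure if and only if $\delta_{a_j}(\phi)=0$ for all $j$. The
sets
\[
O_{jk}=\{\phi\in\mathcal S_c:\delta_{a_j}(\phi)<1/k,\ s(\phi)<c+1/k\}
\]
are open in $\mathcal S_c$.

They are also dense. Let $s(\phi)>c$, and apply Lemma~\ref{lcode} with any
finite set $\mathcal X\ni a_j$ and any $\eps<1/(2k)$. Taking $\psi=\phi'$ in
(\ref{ecode}) shows that $|\phi'(a)-\phi(a)|\le\eps$ for $a\in\mathcal X$, so
$\phi'$ can be made arbitrarily close to $\phi$. Using (\ref{ecode}) once more,
we get $\delta_{a_j}(\phi')\le2\eps$. Thus $\phi'\in O_{jk}$.

By Baire's theorem, $\bigcap_{j,k}O_{jk}$ is a dense $G_\delta$ in
$\mathcal S_c$. It consists exactly of the invariant pure states with
$s(\phi)=c$.

Finally, if $\phi$ is pure, every decomposition in (\ref{edef}) consists of
multiples of $\phi$. The expression in braces is then the Shannon entropy of a
joint distribution minus the sum of the entropies of its marginals, which is at
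most zero. Hence $h_\phi(\alpha)=0$.
\end{proof}

\begin{thebibliography}{BCSB}

\bibitem[AM]{AM} H. Araki, H. Moriya, {\it Equilibrium statistical mechanics of
Fermion lattice systems}, Rev. Math. Phys. {\bf15} (2003), 93--198.

\bibitem[BG]{BG} S.I. Bezuglyi, V.Ya. Golodets, {\it Dynamical entropy for
Bogoliubov actions of free abelian groups on the CAR-algebra}, Ergodic Theory
Dynam. Systems {\bf17} (1997), 757--782.

\bibitem[BoG]{BoG} S.G. Bobkov, F. G\"otze, {\it Exponential integrability and
transportation cost related to logarithmic Sobolev inequalities}, J. Funct.
Anal. {\bf163} (1999), 1--28.

\bibitem[BCSB]{BCSB} F.G.S.L. Brand\~ao, E. Crosson, M.B. \c Sahino\u glu,
J. Bowen, {\it Quantum error correcting codes in eigenstates of
translation-invariant spin chains}, Phys. Rev. Lett. {\bf123} (2019), 110502.

\bibitem[BR]{BR} O. Bratteli, D.W. Robinson, {\it Operator Algebras and Quantum
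Statistical Mechanics 2}, 2nd ed., Springer, 1997.

\bibitem[CNT]{CNT} A. Connes, H. Narnhofer, W. Thirring, {\it Dynamical entropy
of C$^*$-algebras and von Neumann algebras}, Commun. Math. Phys. {\bf112}
(1987), 691--719.

\bibitem[F]{F} M. Fannes, {\it The entropy density of quasi free states},
Commun. Math. Phys. {\bf31} (1973), 279--290.

\bibitem[FHM]{FHM} M. Fannes, B. Haegeman, M. Mosonyi, {\it Entropy growth of
shift-invariant states on a quantum spin chain}, J. Math. Phys. {\bf44} (2003),
6005--6019.

\bibitem[FNW]{FNW} M. Fannes, B. Nachtergaele, R.F. Werner, {\it Abundance of
translation invariant pure states on quantum spin chains}, Lett. Math. Phys.
{\bf25} (1992), 249--258.

\bibitem[FZ]{FZ} S. Farkas, Z. Zimbor\'as, {\it On the sharpness of the
zero-entropy-density conjecture}, J. Math. Phys. {\bf46} (2005), 123301.

\bibitem[GN]{GN} V.Ya. Golodets, S.V. Neshveyev, {\it Entropy for Bogoliubov
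actions of torsion-free abelian groups on the CAR-algebra}, Ergodic Theory
Dynam. Systems {\bf20} (2000), 1111--1125.

\bibitem[H]{H} B. Hayes, {\it Sofic entropy of Gaussian actions}, Ergodic
Theory Dynam. Systems {\bf37} (2017), 2187--2222.

\bibitem[JPS]{JPS} V. Jak\v si\'c, C.-A. Pillet, A. Szczepanek, {\it Entropy
maximization and weak Gibbsianity of quasi-free fermionic states},
arXiv:2603.14020.

\bibitem[LR]{LR} O.E. Lanford, D.W. Robinson, {\it Approach to equilibrium of
free quantum systems}, Commun. Math. Phys. {\bf24} (1972), 193--210.

\bibitem[L]{L} M. Ledoux, {\it The Concentration of Measure Phenomenon}, Amer.
Math. Soc., 2001.

\bibitem[LW]{LW} E. Lindenstrauss, B. Weiss, {\it Mean topological dimension},
Israel J. Math. {\bf115} (2000), 1--24.

\bibitem[LL]{LL} R. Liu, L. van Luijk, {\it An entropic characterization of
Haag duality}, arXiv:2609.13550.

\bibitem[N]{N} S.V. Neshveyev, {\it Entropy of Bogoliubov automorphisms of CAR
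and CCR algebras with respect to quasi-free states}, Rev. Math. Phys. {\bf13}
(2001), 29--50; arXiv:math/0002078.

\bibitem[NS]{NS} S. Neshveyev, E. St{\o}rmer, {\it Dynamical Entropy in
Operator Algebras}, Springer, 2006.

\bibitem[OP]{OP} M. Ohya, D. Petz, {\it Quantum Entropy and Its Use}, Springer,
1993.

\bibitem[OW]{OW} D.S. Ornstein, B. Weiss, {\it Entropy and isomorphism theorems
for actions of amenable groups}, J. Analyse Math. {\bf48} (1987), 1--141.

\bibitem[PS]{PS} Y.M. Park, H.H. Shin, {\it Dynamical entropy of space
translations of CAR and CCR algebras with respect to quasi-free states},
Commun. Math. Phys. {\bf152} (1993), 497--537.

\bibitem[SV]{SV} E. St{\o}rmer, D. Voiculescu, {\it Entropy of Bogoliubov
automorphisms of the canonical anticommutation relations}, Commun. Math. Phys.
{\bf133} (1990), 521--542.

\bibitem[V]{V} D. Voiculescu, {\it Dynamical approximation entropies and
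topological entropy in operator algebras}, Commun. Math. Phys. {\bf170} (1995),
249--281.

\end{thebibliography}

\end{document}
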